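\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{example}{Example}[section]

\def\O{{\mathcal O}}
\def\L{{\mathcal L}}
\def\E{{\mathcal E}}
\def\A{{\mathcal A}}
\def\KK{{\mathcal K}}
\def\HH{{\mathcal H}}
\def\CC{{\mathcal C}}
\def\K{{\mathbb K}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\B{{\mathbb B}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\PU}{PU}

\begin{document}

\title{Arrangements of divisors and projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a big simple normal crossing divisor in a complex projective manifold $Y$ of dimension $n\geq 2$. Assume that the loops around the
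components through any one point are linearly independent in the homology of $Y\setminus D$. We construct projective manifolds $X$, generically
finite over $Y$, whose Chern numbers divided by the degree approach the log Chern numbers of $(Y,D)$. The fundamental group of $X$ is the product
of $\pi_1(Y)$ with any prescribed projective group, and $K_X$ is ample under a mild positivity condition. This extends a theorem of Urz\'ua on
arrangements of curves, and it applies to all essential hyperplane arrangements. The same construction shows that the Miyaoka-Yau inequality is
asymptotically sharp for simply connected manifolds in dimensions $n\leq 10$ and $n=13$.
\end{abstract}

\maketitle

\section{Introduction.} \label{s1}

A nonsingular projective variety $X$ of dimension $n$ has a Chern number
$$c_I(X):=c_{i_1}(X)\cdots c_{i_k}(X)$$
for each partition $I=(i_1,\ldots,i_k)$ of $n$. If $D=\sum D_i$ is a simple normal crossing divisor in a nonsingular projective variety $Y$, the
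bundle $\Omega^1_Y(\log D)^*$ gives in the same way the log Chern numbers $\bar c_I(Y,D)$. These can often be read from the combinatorics of an
arrangement, and so one wants to transfer them to projective varieties.

Urz\'ua \cite[Theorem 7.1]{U} did this for surfaces. When $(Y,D)$ comes from a simple crossing divisible arrangement of curves and
$\bar c_2\neq 0$, he proved that the Chern ratios $c_1^2/c_2$ of random $p$-th root covers of $Y$ approach $\bar c_1^2/\bar c_2$. His surfaces need
not be minimal. He computed their fundamental group when $D$ contains a section and a simply connected fiber of a fibration.

We prove a version of this theorem for all dimensions and all Chern numbers, in which the fundamental group and the canonical class are also under
control. Divisibility is replaced by a weaker condition. We call $D$ \textbf{independent} if the loops around the components through any one point
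are linearly independent in $H_1(Y\setminus D,\Q)$ (see Definition \ref{d21}).

\vspace{0.2cm} \textbf{Theorem \ref{t71}.} Let $(Y,D)$ be a log variety over $\C$ of dimension $n\geq 2$, with $D$ independent. Assume that $D$ is
big or, more generally, that $Y\setminus D$ has maximal Albanese dimension. Let $\Gamma$ be a projective group. Then, there are nonsingular projective
varieties $X_k$ and generically finite surjective morphisms $f_k:X_k\to Y$, with $\deg f_k\to\infty$, such that
\begin{itemize}
\item[1.] $c_I(X_k)/\deg f_k$ tends to $\bar c_I(Y,D)$ for every partition $I$ of $n$.
\item[2.] $\pi_1(X_k)\simeq \pi_1(Y)\times\Gamma$.
\item[3.] $K_{X_k}$ is ample, provided that $K_Y+\sum a_iD_i$ is ample for some $a_i\in\Q$.
\end{itemize}
\vspace{0.2cm}

The theorem applies to every arrangement considered by Urz\'ua in which at least two curves meet (Corollary \ref{c71}). It also shows that the log
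Chern ratios of any essential hyperplane arrangement in $\P^n$ are limits of Chern ratios of simply connected varieties with ample canonical class
(Corollary \ref{c72}). None of the three hypotheses on $(Y,D)$ can be deleted (Remark \ref{r71}). Unlike Urz\'ua's result, Theorem \ref{t71} is
proved only over $\C$. The approximation of Chern numbers alone is much easier, and it holds for any independent divisor in any characteristic
(Proposition \ref{p21}).

Most of the work after \cite{U} concerns surfaces. Roulleau and Urz\'ua \cite{RU} used root covers along special arrangements to prove that the
Chern ratios of simply connected surfaces of general type are dense in $[2,3]$. Troncoso and Urz\'ua \cite{TU} obtained density in $[1,3]$ for any
projective fundamental group. Falla Luza \cite{FL} extended this to $[\frac12,3]$, with ample canonical class in the range $[\frac12,2]$. In higher
dimensions, the closest result is due to Torres-Nova \cite{TN}, who asks whether Urz\'ua's asymptotic phenomenon persists there. He proves it for
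root covers with nonsingular branch divisor, and for partial resolutions, with cyclic quotient singularities, of suitable root covers of threefolds.
He leaves minimal models as a goal.

Our varieties are not root covers. We start with an abelian cover $F\to Y$, as in the work of Hirzebruch \cite{Hi} and Hunt \cite{Hu}. It has the
right Chern numbers, but in general it has a large fundamental group. It also carries a base point free line bundle which is small compared with the
classes coming from $Y$; Pardini \cite{Pa} used this feature of multiplication maps to prove the Severi inequality. We use that bundle to cut out an
invariant subvariety of $F\times C$, where $C$ is a variant of the Godeaux-Serre varieties \cite{Se}, and we divide by the Galois group. Complete
intersections in products, without group actions, appear in \cite{Ca,TU,FL}. The new step is to force the subvariety through finitely many chosen
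orbits of fixed points, in a way that has an explicit resolution. This kills the unwanted loops, keeps the canonical class ample, and changes the
Chern numbers by a bounded amount.

The construction also applies to ball quotients. By Yau \cite{Y}, a variety with ample canonical class satisfies
$c_1^n/(c_1^{n-2}c_2)\leq 2(n+1)/n$, with equality only for ball quotients. For $n=2$, simply connected examples approach this bound by \cite{RU}.

\vspace{0.2cm} \textbf{Corollary \ref{c81}.} Let $2\leq n\leq 10$ or $n=13$. Then, there are nonsingular simply connected projective $n$-folds with
ample canonical class and $c_1^n/(c_1^{n-2}c_2)$ arbitrarily close to $2(n+1)/n$. \vspace{0.2cm}

The restriction on $n$ comes only from the need for an arithmetic lattice generated by complex reflections (Theorem \ref{t81}).

\vspace{0.1cm} Conventions: $n\geq 2$, and varieties are irreducible. A projective group is the fundamental group of a nonsingular complex projective
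variety; it may be trivial. We write $\equiv$ for numerical equivalence, and we often omit pull-backs. The ground field is $\C$ from Section \ref{s3} on.
By the \underline{Lefschetz theorem} we mean the following case of \cite[Part II, 1.1]{GM}. Let $Z$ be a nonsingular quasi-projective variety of
dimension at least $3$, with a base point free linear system whose morphism has finite fibers. Then a general member $Z'$ is nonsingular and
connected, and $\pi_1(Z')\to\pi_1(Z)$ is an isomorphism.

\tableofcontents

\section{Log varieties and independent divisors.} \label{s2}

Let $\K$ be an algebraically closed field. A \underline{log variety} $(Y,D)$ is a nonsingular projective variety $Y$ of dimension $n$ over $\K$,
together with a reduced simple normal crossing divisor $D=\sum_{i=1}^rD_i$. We put $U:=Y\setminus D$ and $\bar c(Y,D):=c(\Omega^1_Y(\log D)^*)$. The
exact sequence $0\to T_Y(-\log D)\to T_Y\to\bigoplus\O_{D_i}(D_i)\to 0$ gives
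\begin{equation} \label{e1}
T_Y=T_Y(-\log D)+\sum_i\big(\O(D_i)-\O\big), \qquad c(Y)=\bar c(Y,D)\prod_i(1+D_i),
\end{equation}
the first equality being in the Grothendieck group.

\begin{defi} \label{d21}
Let $M\subset\Z^r$ be the group of vectors $a$ such that $\sum a_iD_i$ is algebraically equivalent to zero. The divisor $D$ is
\underline{independent} if, whenever distinct components $D_{i_1},\ldots,D_{i_k}$ have a common point, the map $M\to\Z^k$,
$a\mapsto(a_{i_1},\ldots,a_{i_k})$, has finite cokernel.
\end{defi}

Numerical equivalence gives the same notion. Over $\C$, a small loop around $D_i$ is called a \underline{meridian}. The meridians define the last
map in the exact sequence $H_2(Y,\Q)\to\Q^r\to H_1(U,\Q)$, so their span is dual to $M\otimes\Q$. Hence Definition \ref{d21} agrees with the
condition in the introduction.

\begin{example} \label{ex21}
Let $\A$ be a simple crossing divisible arrangement in a surface $Z$, in the sense of \cite{U}. This is a set of nonsingular, pairwise transversal
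curves, divided into blocks. The curves of a block have no common point, and their classes are positive multiples of one line bundle. Let
$\sigma:Y\to Z$ be the blow-up of the points lying on three or more curves, and let $D=\sigma^*(\A)_{\rm red}$.

Let $z$ be a point of $C\in\A$. Using a curve of the same block which misses $z$, we find a numerically trivial $\Q$-divisor supported on $\A$ and
equal to $C$ near $z$. This proves independence at the points that are not blown up. If $z$ is blown up, let $C'$ be a second curve through $z$.
Along the exceptional curve and the strict transform of $C$, the divisors $\sigma^*C$ and $\sigma^*C'$ have multiplicities $(1,1)$ and $(1,0)$. So
$D$ is independent. Every curve of $\A$ is nef, and therefore $D$ is big as soon as two of them meet.
\end{example}

\begin{example} \label{ex22}
Let $\A$ be an arrangement of hyperplanes in $\P^n$ which is \underline{essential}, that is, which has no common point. Let $\sigma:Y\to\P^n$ be
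the blow-up of all intersections of members of $\A$, in order of increasing dimension, and let $D=\sigma^*(\A)_{\rm red}$ \cite{DP}. The components
of $D$ through a point correspond to a chain of intersections $L_1\subsetneq\cdots\subsetneq L_k$. Choose $H_0,\ldots,H_k\in\A$ so that $H_j$
contains $L_l$ exactly when $l\leq j$. The divisors $\sigma^*(H_j-H_0)$ have a triangular matrix of multiplicities along these components, and so $D$
is independent. Moreover, some combination of the $D_i$ is ample.
\end{example}

The following variant of Hirzebruch's construction \cite{Hi} gives the numerical statement by itself.

\begin{prop} \label{p21}
Let $D$ be independent. For every large prime $p$, there is a finite morphism $f:X\to Y$ with $X$ nonsingular and
$c_I(X)/\deg f=\bar c_I(Y,D)+O(1/p)$ for all $I$.
\end{prop}

\begin{proof}
The group ${\rm Pic}^0(Y)$ is divisible. So, for $a$ in a basis of $M$, we can choose a $p$-th root of $\O_Y(\sum a_iD_i)$. These roots define an
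\'etale cover of $U$. Let $X$ be the normalization of $Y$ in one of its components. Near a point where $D=\{y_1\cdots y_k=0\}$, the map
$M\to(\Z/p\Z)^k$ is onto, and so $f$ is given \'etale locally by $y_j=x_j^p$ for $j\leq k$. Hence $X$ is nonsingular and its log tangent bundle is
the pull-back of that of $Y$. By \eqref{e1}, $c(X)=f^*\big(\bar c(Y,D)\prod(1+D_i/p)\big)$.
\end{proof}

\section{Covers from the quasi-Albanese map.} \label{s3}

Let $(Y,D)$ be a log variety over $\C$ with $D$ independent. Integration of log $1$-forms gives the quasi-Albanese map $\alpha:U\to J$ \cite{Ii}.
The group $J$, written multiplicatively, is an extension of $\Alb(Y)$ by a torus $T$, and $\alpha$ identifies $H_1(J,\Z)$ with $H_1(U,\Z)$ modulo
torsion. We say that $U$ has \underline{maximal Albanese dimension} if $\alpha$ is generically finite onto its image.

The meridian of $D_i$ defines an element $v_i$ of $N:=H_1(T,\Z)={\rm Hom}(\C^*,T)$. Suppose that $D_1,\ldots,D_k$ are the components through a point
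$y$, with equations $y_1,\ldots,y_k$ in a polydisc. Then
\begin{equation} \label{e2}
\alpha=v_1(y_1)\cdots v_k(y_k)\cdot h,
\end{equation}
where $h$ is a holomorphic map from the polydisc to $J$. The vectors $v_1,\ldots,v_k$ are linearly independent. Let $\CC_y\subset N\otimes\R$ be the
cone they generate.

As in the theory of tropical compactifications \cite{Te}, we fix a regular projective fan in which every $\CC_y$ is a union of cones. To get one, cut
$N\otimes \R$ by enough rational hyperplanes and resolve. Let $W_T$ be its toric variety, and let $W:=J\times^TW_T$. This is a nonsingular projective
compactification of $J$, fibered over $\Alb(Y)$. Denote its boundary components by $W_\lambda$. Translations extend to $W$. So does the $m$-th power
map $[m]$, and $[m]^*W_\lambda=mW_\lambda$.

We only consider $m$ divisible enough that $m(N\cap\R\CC_y)\subset\Z v_1+\cdots+\Z v_k$ for all $y$, where $\R\CC_y$ is the linear span. The variety
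$$U_m:=\{(y,t)\in U\times J:\ \alpha(y)=t^m\}$$
is a connected \'etale cover of $U$, whose group is the $m$-torsion subgroup $J[m]$. Let $F$ be the normalization of the closure of $U_m$ in
$Y\times W$, with projections $g:F\to Y$ and $\varphi:F\to W$. The group $J[m]$ acts on $F$. Put $D_F:=F\setminus U_m$.

\begin{prop} \label{p31}
The pair $(F,D_F)$ is a log variety, with the following properties.
\begin{itemize}
\item[1.] $\Omega^1_F(\log D_F)=g^*\Omega^1_Y(\log D)$. Each $\varphi^*W_\lambda$ is reduced and nonsingular, and $D_F=\sum\varphi^*W_\lambda$.
\item[2.] If $D$ is big, then $U$ has maximal Albanese dimension.
\item[3.] If $K_Y+\sum a_iD_i$ is ample for some $a_i\in\Q$, then $K_F$ is $\varphi$-ample.
\item[4.] Assume that $U$ has maximal Albanese dimension, and let $x$ be a general point of a component of $D_F$. Then $\varphi$ is an immersion at
every point of $\varphi^{-1}(\varphi(x))$.
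\end{itemize}
\end{prop}

\begin{proof}
We work over the polydisc in \eqref{e2}. After translating $W$ by an $m$-th root of $h$, we may assume $h=1$. Then $U_m$ is the restriction of a
union of $J[m]$-translates of $H\times\C^{n-k}$, where $H$ is the identity component of
$$\{(y,t)\in(\C^*)^k\times T:\ v_1(y_1)\cdots v_k(y_k)=t^m\}.$$
The cocharacters of $H$ are the pairs $(a,u)\in\Z^k\times N$ with $\sum a_jv_j=mu$. By independence and the choice of $m$, the map $(a,u)\mapsto u$
identifies them with $N\cap\R\CC_y$. The normalized closure of $H$ in $\C^k\times W_T$ is the toric variety with this lattice, whose cones are those
of our fan contained in $\CC_y$. They are regular. This proves the first assertion and part 1.

By part 1, each component of $D_F$ is a connected component of some $\varphi^*W_\lambda$. Hence it has degree zero on any curve contracted by
$\varphi$. If $D$ is big, no such curve passes through a general point of $F$, and this proves part 2. It also follows that
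$K_F=g^*(K_Y+D)-D_F$ is numerically equivalent to $g^*(K_Y+\sum a_iD_i)$ on the fibers of $\varphi$. Since $g$ is finite on these fibers, we get
part 3.

For part 4, let $F\to F_0\to W$ be the Stein factorization of $\varphi$. The first map is birational with connected fibers. Each component of
$\varphi^*W_\lambda$ therefore maps onto a connected component of the pull-back of $W_\lambda$ to $F_0$, which is a Cartier divisor. So $\varphi$ is
generically finite on all these components. The points where $\varphi|_{\varphi^*W_\lambda}$ is not an immersion thus form a set of dimension at most
$n-2$, whose image misses $\varphi(x)$. Finally, $\varphi$ is transversal to $W_\lambda$ by part 1, and so it is an immersion wherever this
restriction is.
\end{proof}

\section{Godeaux-Serre varieties with fixed divisors.} \label{s4}

Let $G$ be a finite group, let $\gamma_1,\ldots,\gamma_s$ be nontrivial elements of $G$, and let $\rho\geq 2$ be an integer. Let $S$ be a
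nonsingular projective variety with $\pi_1(S)=\Gamma$, on which $G$ acts trivially. Let $R$ be the sum of $\rho+s+1$ copies of the regular
representation of $G$. We put
$$P:=\P(R)\times S, \qquad B:=\O(1)\boxtimes(\text{an ample line bundle on }S).$$
The eigenspaces in $R$ of a nontrivial element of $G$ have codimension greater than $\rho$. So the locus $P^\circ$ where $G$ acts freely is the
product of $S$ with a simply connected variety, and its complement has codimension greater than $\rho$.

Let $o_i$ be the order of $\gamma_i$, and let $\zeta_i$ be a primitive $o_i$-th root of unity. Let $c_i\in P$ be a point whose first coordinate is
the line spanned by $\sum_{k=1}^{o_i}\zeta_i^k\gamma_i^k$ in the $i$-th copy of the regular representation. The $c_i$ lie in distinct orbits. The
stabilizer of $c_i$ is $\langle\gamma_i\rangle$, and it acts faithfully on the fiber of $B$.

\begin{prop} \label{p41}
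There are a nonsingular projective variety $C$ of dimension $\rho$ with an action of $G$, and an equivariant morphism $\nu:C\to P$, such that
\begin{itemize}
\item[1.] $\Delta_i:=\nu^{-1}(c_i)_{\rm red}$ is a nonsingular prime divisor, fixed pointwise by $\gamma_i$. The group $\langle\gamma_i\rangle$
acts faithfully on its normal bundle.
\item[2.] If $\Delta$ is the union of all translates of the $\Delta_i$, then $-\Delta$ is $\nu$-ample.
\item[3.] The map $\nu$ embeds $C^\circ:=C\setminus\Delta$ in $P^\circ$, and $\pi_1(C^\circ)\simeq\pi_1(P^\circ)$.
\item[4.] There is a class $\kappa$ in the Chow ring of $P$ such that $c(C)-\nu^*\kappa$ is supported on $\Delta$.
\end{itemize}
\end{prop}

\begin{proof}
Choose local parameters $z_k$ at $c_i$ with $\gamma_i^*z_k=\zeta_i^{d_k}z_k$ and $1\leq d_k\leq o_i$. More than $\rho$ of the weights $d_k$ are
equal to $1$. Let $\tilde P\to P$ be the weighted blow-up with these weights, performed equivariantly along the orbits of all the $c_i$. If $d_1=1$,
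then $\tilde P$ has a nonsingular chart
$$z_1=\tau,\qquad z_k=\tau^{d_k}z'_k\quad(k\geq2).$$
There $\gamma_i$ multiplies $\tau$ by $\zeta_i$ and fixes the $z'_k$. Consider the exceptional points lying in none of the charts of this kind or
their translates, together with the closure of the nonexceptional points having nontrivial stabilizer. This is an invariant closed subset of codimension
greater than $\rho$. Let $P'$ be its complement. It is nonsingular, and it is the union of $P^\circ$ and a nonsingular exceptional divisor.

Let $C$ be the preimage in $\tilde P$ of a general $\rho$-dimensional linear section of $\tilde P/G$, in some projective embedding. Then
$C\subset P'$. Parts 1 and 2 follow from Bertini's theorem and the charts, and part 3 follows from the Lefschetz theorem on $P^\circ$. By
adjunction, $c(C)$ is the restriction of a class on $P'$. The restriction of that class to $P^\circ$ extends to a class $\kappa$ on $P$, and the
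localization sequence gives part 4.
\end{proof}

We write $G\Delta_i$ for the union of the translates of $\Delta_i$. By part 4, there are integers $k_i$ and a divisor $K'$ on $P$ such that
\begin{equation} \label{e3}
K_C=\nu^*K'+\sum_i k_i\,G\Delta_i.
\end{equation}

\section{Invariant complete intersections.} \label{s5}

Let $F$ be a nonsingular projective variety of dimension $n$. Let $G$ be a finite group acting on $F$, not necessarily faithfully, and let $A$ be a
$G$-linearized line bundle. Let $V\subset H^0(F,A)$ be an invariant subspace without base points, whose morphism $\varphi$ is generically finite
onto its image.

\begin{defi} \label{d51}
A \underline{mark} is a pair $(\gamma,x)$, where $1\neq\gamma\in G$ fixes $x\in F$, and $\varphi$ is an immersion at every point of
$\varphi^{-1}(\varphi(x))$. A \underline{marking of type $(q,s)$} is a set of at most $s$ marks $(\gamma_i,x_i)$ such that each $\gamma_i$ has at
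most $q$ distinct eigenvalues on $V$.
\end{defi}

Fix such a marking and a projective group $\Gamma$. Let $C$ be the variety of Proposition \ref{p41} for
$$\rho:=(n+1)qs+n+2.$$
It will be essential that $\rho$ does not depend on the order of $G$. We now make three choices.

\vspace{0.1cm}\textbf{(1)} The set $\Phi_i:=\varphi^{-1}(\varphi(x_i))$ is finite. Write $V=V_i\oplus\C u_i$, where $V_i$ consists of the sections
vanishing at $x_i$, and $u_i$ is an eigenvector of $\gamma_i$. Take $n+1$ general elements in each eigenspace of $\gamma_i$ in $V_i$. Their common
zero set is $\Phi_i$, and their differentials span the cotangent space at each point of $\Phi_i$. Place them in a row $(u_{i1},\ldots,u_{i\rho})$,
filled out with zeros, so that each column of the matrix $(u_{ij})$ has at most one nonzero entry.

\vspace{0.1cm}\textbf{(2)} For each $j$, choose $0\leq\beta_j<|G|$ so that $\gamma_i$ acts trivially on $\C u_{ij}\otimes B^{\beta_j}|_{c_i}$
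whenever $u_{ij}\neq0$. This is possible because $\langle\gamma_i\rangle$ acts faithfully on $B|_{c_i}$.

\vspace{0.1cm}\textbf{(3)} Fix $w_0$ greater than $|G|$ and all the $|k_i|$, such that $\O_C(-w\Delta)$ is $\nu$-generated for all $w\geq w_0$. By
part 1 of Proposition \ref{p41}, we can choose integers $w_0\leq w_{ij}<2w_0$ so that $\gamma_i$ acts trivially on the line bundle
$\C u_i\otimes B^{\beta_j}(-w_{ij}\Delta_i)|_{\Delta_i}$. Put $\Delta^{(j)}:=\sum_iw_{ij}\,G\Delta_i$.

\vspace{0.1cm} The only parameter left is a large multiple $b$ of $|G|$. Put $b_j:=b+\beta_j$, and
$$\E_j:=A\boxtimes B^{b_j},\qquad \E:=\bigoplus_{j=1}^\rho\E_j,\qquad
\L_j:=\Big(V\otimes H^0\big(C,B^{b_j}(-\Delta^{(j)})\big)\Big)^G\subset H^0(F\times C,\E_j).$$
Let $x\in\Phi_i$. An element of $\L_j$, seen as a section of $\E_j(-\Delta^{(j)})$, restricts on $\{x\}\times\Delta_i$ to a section of
$\O_{\Delta_i}(-w_{ij}\Delta_i)$. We call it the \underline{leading term} at $x$.

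\begin{lem} \label{l51}
For $b$ large, the following hold.
\begin{itemize}
\item[1.] $\L_j$ restricts to all of $V$ on $F\times\{c\}$ for each $c\in C^\circ$, and it separates points of $F\times C^\circ$ having different
images in $C^\circ/G$.
\item[2.] For each $x\in\Phi_i$, the leading terms at $x$ of the elements of $\L_j$ have no common zero.
\item[3.] There is an invariant section $\xi_j^0$ of $\E_j$ which, for each $i$, agrees with $u_{ij}\otimes e_{ij}$ modulo
$\O(-(w_{ij}+1)\Delta_i)$ near $F\times\Delta_i$. Here $e_{ij}$ is a local generator of $B^{b_j}$ at $c_i$.
\end{itemize}
\end{lem}

\begin{proof}
The bundle $B^{|G|}$ descends to an ample bundle on $P/G$. Push $V\otimes B^{\beta_j}(-\Delta^{(j)})$ forward to $P/G$, take invariants, and twist
by the $(b/|G|)$-th power of this ample bundle. We get a coherent sheaf whose space of sections is $\L_j$, and whose fiber at a point of $C^\circ/G$
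is $V$. It is globally generated for $b$ large. Multiplying by a very ample system on $P/G$, and increasing $b$, we obtain part 1.

By Serre vanishing and averaging, $\L_j$ maps onto the $\gamma_i$-invariant part of the fiber of $\nu_*\big(V\otimes B^{b_j}(-\Delta^{(j)})\big)$ at
$c_i$. This part contains the $\gamma_i$-average of $u_i\otimes p$, for any section $p$ of $B^{b_j}(-w_{ij}\Delta_i)$ defined near $\Delta_i$. By
(3), averaging does not change the restriction to $\Delta_i$, and the sections $p$ have no common zero there. Since $u_i(x)\neq0$, this gives part 2.

For part 3, take $e_{ij}$ to be an eigenvector of $\gamma_i$. By (2), $u_{ij}\otimes e_{ij}$ is invariant under the stabilizer of $c_i$. These
elements therefore define an invariant jet of $V\otimes B^{b_j}$, of order $2w_0$, along the finite set $\nu(\Delta)\subset P$. It lifts to a global
section by Serre vanishing, and we average that section.
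\end{proof}

Take $\xi_j:=\xi_j^0+\eta_j$, with $\eta_j\in\L_j$ general. Let $X'$ be the closure in $F\times C$ of
$$\{\xi_1=\cdots=\xi_\rho=0\}\cap(F\times C^\circ).$$
We define $X:=X'/G$, with quotient map $\pi:X'\to X$. It comes with a morphism $X\to F/G\times S$.

Let $F^\circ\subset F$ be the union of the finite fibers of $\varphi$. Put $Z:=(F\times C^\circ)/G$ and $Z^\circ:=(F^\circ\times C^\circ)/G$. By
part 1 of Lemma \ref{l51}, the systems $\C\xi_j^0+\L_j$ have no base points on $Z$, and their morphisms have finite fibers on $Z^\circ$. By
Bertini's theorem, $X\cap Z$ is nonsingular of dimension $n$, and $X\cap Z^\circ$ is dense in it. The Lefschetz theorem, applied $\rho$ times, shows
that $X\cap Z^\circ$ is connected and that
\begin{equation} \label{e4}
\pi_1(X\cap Z^\circ)\simeq\pi_1(Z^\circ).
\end{equation}
In particular $X'$ is irreducible. It remains to describe $X'$ over $\Delta$.

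\begin{prop} \label{p51}
The varieties $X'$ and $X$ are nonsingular. The intersection of $X'$ with $F\times\Delta_i$ is transversal, and it is the disjoint union of the
divisors $E_x:=X'\cap(\{x\}\times\Delta_i)$, $x\in\Phi_i$. For each $x$ there is a set $\KK\subset\{1,\ldots,\rho\}$ of $n$ indices, independent of
$b$, such that
\begin{itemize}
\item[1.] $E_x$ is a complete intersection in $\Delta_i$ of ample divisors of classes $-w_{ij}\Delta_i$, $j\notin\KK$.
\item[2.] The map from the normal bundle of $X'$ to $\E|_{X'}$, given by the $d\xi_j$, is injective, and its cokernel near $E_x$ is
$\bigoplus_{j\notin\KK}\O_{w_{ij}E_x}$.
\end{itemize}
\end{prop}

\begin{proof}
On $F\times\Delta_i$ we have $\xi_j=u_{ij}\otimes e_{ij}$, so the common zeros there form $\Phi_i\times\Delta_i$. Fix $x\in\Phi_i$, write
$w_j=w_{ij}$ and $t_j=u_{ij}/u_i$, and trivialize $\E_j$ near $\{x\}\times\Delta_i$ by $u_i\otimes e_{ij}$. If $\tau$ is the canonical section of
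$\O_C(\Delta_i)$, then
$$\xi_j=t_j+\tau^{w_j}h_j,$$
where the restriction of $h_j$ to $\{x\}\times\Delta_i$ is the leading term $p_j$ of $\eta_j$.

Order the indices by decreasing $w_j$. Let $\KK$ be the set of $j$ for which $dt_j(x)$ is not in the span of the earlier differentials. Then the
$t_k$, $k\in\KK$, are coordinates on $F$ at $x$. For $j\notin\KK$ we have
$$t_j=\sum_{k\in\KK,\ w_k\geq w_j}a_{jk}t_k+(\text{terms of order at least $2$}),\qquad a_{jk}\in\C.$$
By the implicit function theorem, the equations $\xi_k=0$, $k\in\KK$, define near $\{x\}\times\Delta_i$ the graph $H$ of a holomorphic map from a
neighborhood of $\Delta_i$ to $F$. This map sends $\Delta_i$ to $x$, and $t_k=-\tau^{w_k}h_k$ on $H$. The terms of order at least $2$ are thus
divisible by $\tau^{2w_0}$, and $2w_0>w_j$. So, for $j\notin\KK$,
$$\xi_j|_H=\tau^{w_j}\psi_j,\qquad \psi_j|_{\Delta_i}=p_j-\sum_{k\in\KK,\ w_k=w_j}a_{jk}p_k.$$
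Once the $\eta_k$ with $k\in\KK$ are fixed, each $\psi_j|_{\Delta_i}$ moves independently in a translate of a base point free space of sections, by part 2 of
Lemma \ref{l51}. By Bertini's theorem, for general $\eta_j$ they cut out transversally a subvariety of $\Delta_i$ of dimension $n-1$. It is not empty,
because $-\Delta_i|_{\Delta_i}$ is ample.

Hence, near $\{x\}\times\Delta_i$, the equations $\psi_j=0$ define a submanifold of $H$ transversal to $\tau=0$, and this submanifold is $X'$. This
proves part 1 and the assertions about $X'$. The normal bundle of $H$ maps isomorphically to $\bigoplus_{k\in\KK}\E_k$. The normal bundle of $X'$
in $H$ is $\bigoplus_{j\notin\KK}\E_j(-w_jE_x)$, and it maps to $\bigoplus_{j\notin\KK}\E_j$ by the $\tau^{w_j}$. This gives part 2.

Finally, $G$ acts freely over $C^\circ$. The stabilizer of a point of $E_x$ is the stabilizer of $x$ in $\langle\gamma_i\rangle$, which fixes the
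divisor $E_x$ pointwise. So $X$ is nonsingular.
\end{proof}

\section{Numerical invariants and fundamental group.} \label{s6}

We keep the notation of Section \ref{s5}. Let $E$ run over the components of $X'\cap(F\times\Delta)$. Each of them is a translate of some $E_x$, from
which it inherits $i$, $\KK$ and the $w_j$. Let $e_E$ be the ramification index of $\pi$ along $E$. These data, and the number of components, do not
depend on $b$. The log tangent bundle of $(X',\sum E)$ is the pull-back of that of its quotient. So \eqref{e1} and Proposition \ref{p51} give, in
the Grothendieck group of $X'$,
\begin{equation} \label{e5}
\pi^*T_X=T_F+T_C-\E+\sum_E\Big(\O(e_EE)-\O(E)+\sum_{j\notin\KK}\big(\O-\O(-w_jE)\big)\Big).
\end{equation}

\begin{prop} \label{p61}
Let $\bar G$ be the image of $G$ in ${\rm Aut}(F)$, and let $d_b$ be the degree of $X\to F/G$. Then $d_b\to\infty$ as $b\to\infty$, and
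$$\lim_{b\to\infty}\frac{c_I(X)}{d_b}=\frac{c_I(F)+A\cdot Q_I}{|\bar G|}.$$
Here $Q_I$ is a polynomial in $A$ and the Chern classes of $F$, whose coefficients depend only on $I$ and $\rho$.
\end{prop}

\begin{proof}
Let $\delta$ be the monomial $c_I$ evaluated on the total class $c(F)\,\kappa\,\prod_j(1+A+b_jB)^{-1}$. By \eqref{e5} and part 4 of Proposition
\ref{p41}, the difference $|G|\,c_I(X)-\int_{X'}\delta$ is a sum of integrals over the divisors $E$. On $E$, the classes $A$, $B$ and $c_k(F)$,
$k>0$, vanish. What remains of each integrand is the restriction of a class on a translate of $\Delta_i$. Neither this class nor the class of $E$ in
that translate depends on $b$. So the difference does not depend on $b$.

The zero scheme of $(\xi_1,\ldots,\xi_\rho)$ coincides with $X'$ away from the translates of the sets $\Phi_i\times\Delta_i$. Hence
$c_\rho(\E)-[X']$ is represented by a cycle supported on these sets \cite[14.1]{Fu}. They have finite image in $F\times P$, and $\delta$ is pulled
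back from $F\times P$. Therefore
$$|G|\,c_I(X)=\int_{F\times C}\delta\cdot\prod_{j=1}^\rho(A+b_jB)+O(1).$$
The integral is a polynomial in $b$ of degree at most $\rho=\dim C$. To find the coefficient of $b^\rho$, we may replace $\kappa$ by $1$ and $b_j$
by $b$. Put $\theta=A+bB$, and expand the value of $c_I$ on $c(F)(1+\theta)^{-\rho}$ as $\sum_{k=0}^n\theta^kR_k$. The $R_k$ are polynomials in the
Chern classes of $F$ depending only on $I$ and $\rho$, and $R_0=c_I(F)$. We obtain
$$|G|\,c_I(X)=b^\rho\Big(\int_CB^\rho\Big)\sum_{k=0}^n\binom{\rho+k}{k}A^k\cdot R_k+O(b^{\rho-1}).$$
The degree of $X'\to F$ is $b_1\cdots b_\rho\int_CB^\rho>0$, and it is also equal to $d_b|G|/|\bar G|$. The result follows.
\end{proof}

For a trivial group and $n=\rho=2$, the last sum is the one computed in \cite{FL}.

\begin{prop} \label{p62}
If $K_F$ is $\varphi$-ample, then $K_X$ is ample for $b$ large.
\end{prop}

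\begin{proof}
By the cone theorem \cite[Theorem 1.24]{KM}, every $K_F$-negative extremal ray contains a curve $\ell$ with $-K_F\cdot\ell\leq n+1$. It is not
contracted by $\varphi$, so $A\cdot\ell\geq1$. Hence $K_F+(n+1)A$ is nef. Since $K_F+tA$ is ample for $t$ large and $\rho>n+1$, the divisor
$K_F+\rho A$ is ample.

By \eqref{e3} and \eqref{e5},
$$\pi^*K_X=K_F+\rho A+K'+\Big(\sum_jb_j\Big)B-\sum_E\mu_EE,\qquad \mu_E:=\sum_{j\notin\KK}w_j+e_E-1-k_i.$$
The integers $\mu_E$ do not depend on $b$, and they are positive by the choice of $w_0$. Fix an integer $\mu\geq1$ bounding all of them. As
$-\Delta$ is $\nu$-ample, the divisor
$$L:=K_F+\rho A+K'+\Big(\sum_jb_j\Big)B-\mu\Delta$$
is ample on $F\times C$ for $b$ large. On $X'$ we have $\pi^*K_X=L+\sum(\mu-\mu_E)E$. If a curve $\ell\subset X'$ lies in no $E$, then
$\pi^*K_X\cdot\ell\geq L\cdot\ell$. If $\ell\subset E$, then $\pi^*K_X\cdot\ell=-\mu_EE\cdot\ell=\frac{\mu_E}{\mu}L\cdot\ell$. So
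$\pi^*K_X-\frac1\mu L$ is nef, and $K_X$ is ample.
\end{proof}

Let $\Pi(F,G)$ be the orbifold fundamental group. Its elements are the pairs formed by an element of $G$ and a lift of its action to the universal
cover of $F$. It is an extension of $G$ by $\pi_1(F)$, and it maps naturally to $\pi_1(F/G)$. If $G$ acts freely on a simply connected manifold $F_1$,
then $\pi_1((F\times F_1)/G)=\Pi(F,G)$. For a nonempty invariant Zariski open set $F_2\subset F$, the map $\Pi(F_2,G)\to\Pi(F,G)$ is onto.

A mark $(\gamma,x)$ defines a conjugacy class $[\gamma,x]$ in $\Pi(F,G)$, by taking a lift of $\gamma$ which fixes a point over $x$. Let $\Pi_0$ be
the quotient of $\Pi(F,G)$ by the subgroup generated by the classes $[\gamma_i,x_i]$.

\begin{prop} \label{p63}
There is a surjection $\Pi_0\times\Gamma\to\pi_1(X)$ whose composition with $\pi_1(X)\to\pi_1(F/G)\times\Gamma$ is the natural map.
\end{prop}

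\begin{proof}
By part 3 of Proposition \ref{p41}, we have $\pi_1(Z)\simeq\pi_1((F\times P^\circ)/G)=\Pi(F,G)\times\Gamma$.

The kernel of $\pi_1(Z^\circ)\to\pi_1(Z)$ is normally generated by the meridians of the prime divisors contained in $Z\setminus Z^\circ$. Let $y$ be
a general point of a prime divisor in $F\setminus F^\circ$. By part 1 of Lemma \ref{l51}, our linear systems have no base points and have finite fibers on
the $\rho$-dimensional variety $\{y\}\times C^\circ$. So $X'$ meets this variety. By Bertini's theorem, $X$ therefore crosses each of these divisors
transversally at a nonsingular point of $Z\setminus Z^\circ$. Under \eqref{e4}, their meridians become trivial in $X\cap Z$. It follows that
$\pi_1(X\cap Z)\simeq\pi_1(Z)$, and this group maps onto $\pi_1(X)$.

Take a small $\gamma_i$-invariant ball in $X'$ centered at a point of $E_{x_i}$. Inside it, take a path avoiding $E_{x_i}$ from a point $z$ to
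$\gamma_iz$. Its image in $X\cap Z$ is a loop in the class $([\gamma_i,x_i],1)$. This loop is trivial in $X$, since the quotient of the ball by
$\langle\gamma_i\rangle$ is contractible.
\end{proof}

\begin{rmk} \label{r61}
In our applications, a finite group $\bar G$ acts faithfully on $F$, the map $\varphi$ is an equivariant morphism to a projective variety $W$, and
$A=\varphi^*A_W$ for a very ample bundle $A_W$ whose isomorphism class is invariant. We then take for $G$ the group of automorphisms of $A_W$ lying over
elements of $\bar G$ and having determinant $1$ on $H^0(W,A_W)$, each paired with that element. It is an extension of $\bar G$ by a finite cyclic group of
scalars. We take for $V$ the image of $H^0(W,A_W)$.

If the group of scalars is nontrivial, we always mark one of its generators, together with a general point of $F$. This mark has a single
eigenvalue, and its class generates the kernel of $\Pi(F,G)\to\Pi(F,\bar G)$. The other marks can thus be given by elements of $\bar G$, lifted
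arbitrarily, and $\Pi_0$ is the quotient of $\Pi(F,\bar G)$ by their classes. The number of eigenvalues does not depend on the lift.
\end{rmk}

\section{Projective varieties vs. log varieties.} \label{s7}

\begin{thm} \label{t71}
Let $(Y,D)$ be a log variety over $\C$ of dimension $n\geq 2$, with $D$ independent. Assume that $D$ is big or, more generally, that $Y\setminus D$
has maximal Albanese dimension. Let $\Gamma$ be a projective group. Then, there are nonsingular projective varieties $X_k$ and generically finite
surjective morphisms $f_k:X_k\to Y$, with $\deg f_k\to\infty$, such that
\begin{itemize}
\item[1.] $c_I(X_k)/\deg f_k$ tends to $\bar c_I(Y,D)$ for every partition $I$ of $n$.
\item[2.] $\pi_1(X_k)\simeq \pi_1(Y)\times\Gamma$.
\item[3.] $K_{X_k}$ is ample, provided that $K_Y+\sum a_iD_i$ is ample for some $a_i\in\Q$.
\end{itemize}
\end{thm}

\begin{proof}
Let $F$ be the cover of Section \ref{s3} for a large $m$, with $\bar G=J[m]$. The map $\varphi:F\to W$ is generically finite onto its image, by
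hypothesis or by part 2 of Proposition \ref{p31}.

\vspace{0.1cm}\textbf{(1)} \emph{The line bundle.} Fix a combination $\Theta_T$ of the $W_\lambda$ which is very ample on the fibers $W_T$. Fix a
very ample divisor $\Theta$ on $\Alb(Y)$ such that $\Theta_T+\Theta$ is very ample on $W$. Put $A_W:=\O_W(\Theta_T+m\Theta)$. It is very ample, and it
is invariant under $J[m]$ by the theorem of the square. We define $A$, $G$ and $V$ as in Remark \ref{r61}. Since $[m]^*\Theta_T=m\Theta_T$ and
$[m]^*\Theta\equiv m^2\Theta$, we have $A_W\equiv\frac1m[m]^*(\Theta_T+\Theta)$.

\vspace{0.1cm}\textbf{(2)} \emph{The marking.} For each $i$, let $x_i$ be a general point of a component of $D_F$ which dominates $D_i$. Let
$\gamma_i\in T[m]$ be the monodromy of the meridian of $D_i$. It is nontrivial for $m$ large, and it fixes $x_i$. By part 4 of Proposition \ref{p31},
$(\gamma_i,x_i)$ is a mark. The torus $T$ acts on $A_W$. Restricting to fibers, we see that its weights on $H^0(W,A_W)$ are among its weights on
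$H^0(W_T,\Theta_T)$. Hence our marking has type $(q,r+1)$ with $q=h^0(W_T,\Theta_T)$, and so $\rho$ does not depend on $m$.

Let $X$ be the variety of Section \ref{s5}. The map $F/G\to Y$ is birational, so we have a morphism $f:X\to Y$ of degree $d_b$.

\vspace{0.1cm}\textbf{(3)} \emph{The Chern numbers.} The morphism $g':=(g,[m]\circ\varphi):F\to Y\times W$ has degree $|\bar G|$ onto the closure
of the graph of $\alpha$, which does not depend on $m$. The components of each $\varphi^*W_\lambda$ are disjoint. So \eqref{e1} and Proposition
\ref{p31} give
$$c(F)=g'^*\Big(\bar c(Y,D)\prod_\lambda\big(1+\tfrac1mW_\lambda\big)\Big),\qquad A\equiv\tfrac1m\,g'^*(\Theta_T+\Theta).$$
The polynomials $Q_I$ do not depend on $m$ either. By Proposition \ref{p61},
$$\lim_{b\to\infty}\frac{c_I(X)}{\deg f}=\bar c_I(Y,D)+O(1/m).$$
We get part 1 by letting $m\to\infty$, and taking $b$ large enough for each $m$. Part 3 then follows from Propositions \ref{p31} and \ref{p62}.

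\vspace{0.1cm}\textbf{(4)} \emph{The fundamental group.} The group $\pi_1(U)=\Pi(U_m,\bar G)$ maps onto $\Pi(F,\bar G)$, and the meridian of $D_i$
goes to the class $[\gamma_i,x_i]$. The quotient of $\pi_1(U)$ by all meridians is $\pi_1(Y)$. By Proposition \ref{p63}, we have maps
$$\pi_1(Y)\times\Gamma\twoheadrightarrow\Pi_0\times\Gamma\twoheadrightarrow\pi_1(X)\rightarrow\pi_1(Y)\times\Gamma$$
whose composition is the identity. This proves part 2.
\end{proof}

\begin{cor} \label{c71}
Let $\A$ be a simple crossing divisible arrangement in a complex surface $Z$, with associated pair $(Y,D)$. Assume that two of its curves meet, and
that $\bar c_2(Y,D)\neq0$. Then, there are nonsingular projective surfaces $X$ dominating $Z$, with $\pi_1(X)\simeq\pi_1(Z)$ and with
$c_1^2(X)/c_2(X)$ arbitrarily close to $\bar c_1^2(Y,D)/\bar c_2(Y,D)$. If $K_Z$ or $\sum_{C\in\A}C$ is ample, then $K_X$ can be taken ample.
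\end{cor}

\begin{proof}
Apply Theorem \ref{t71} to Example \ref{ex21}. In the last case, $K_Z+a\sum C$ is ample for some $a$. Its pull-back minus a small multiple of the
exceptional divisor of $\sigma$ is ample, and it has the form $K_Y+\sum a_iD_i$.
\end{proof}

In the same way, Example \ref{ex22} gives the following.

\begin{cor} \label{c72}
Let $(Y,D)$ come from an essential hyperplane arrangement in $\P^n(\C)$, and let $\Gamma$ be a projective group. Then, there are nonsingular
projective $n$-folds $X_k$ with ample canonical class and $\pi_1(X_k)\simeq\Gamma$, and integers $d_k\to\infty$, such that $c_I(X_k)/d_k$ tends to
$\bar c_I(Y,D)$ for all $I$.
\end{cor}

\begin{rmk} \label{r71}
Theorem \ref{t71} is false for arbitrary log varieties. Deleting any one hypothesis leads to a counterexample with $n=2$ and $\Gamma=1$.
\begin{itemize}
\item[(i)] Let $D$ be a nonsingular quartic in $Y=\P^2$. Both $D$ and $K_Y+D$ are ample, but $D$ is not independent. We have
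$(\bar c_1^2,\bar c_2)=(1,7)$. For large degree, parts 1 and 3 would contradict Noether's inequality $5c_1^2\geq c_2-36$.
\item[(ii)] Let $D$ consist of three fibers of a ruling of $Y=\P^1\times\P^1$. It is independent, but $U$ does not have maximal Albanese dimension.
We have $\bar c_2=-2$, whereas simply connected surfaces have $c_2>0$. So parts 1 and 2 cannot both hold. The same example shows that Corollary
\ref{c71} cannot be deduced from such an approximation when the curves are disjoint.
\item[(iii)] Blowing up points of $U$ preserves independence and bigness, and eventually makes $\bar c_1^2$ negative. So part 3 needs a positivity
hypothesis.
\end{itemize}
We do not claim that our hypotheses are necessary for each individual pair.
\end{rmk}

\section{Simply connected varieties near the Miyaoka-Yau bound.} \label{s8}

Let $\B$ be the unit ball in $\C^n$. In this section, an \underline{arithmetic lattice} $\Lambda\subset\PU(n,1)$ is a group commensurable with the
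projective unitary group of a Hermitian lattice of signature $(n,1)$ over the integers of an imaginary quadratic field. It is finitely generated and
residually finite, and its commensurator is dense in $\PU(n,1)$. A \underline{complex reflection} is an element of finite order whose fixed locus in
$\B$ is a hypersurface, called its mirror. We use the following facts about neat subgroups $\Lambda_0\subset\Lambda$ of finite index.
\begin{itemize}
\item[(a)] The quotient $U_0=\Lambda_0\backslash\B$ has a canonical toroidal compactification $(Y_0,D_0)$, which is a log variety. The divisor $D_0$
is a disjoint union of abelian varieties with ample conormal bundle. Inclusions of such groups induce finite morphisms, under which the bundles of
log differentials pull back to each other \cite{AMRT,Mok}.
\item[(b)] There is a constant $v\neq0$ such that $\bar c_I(Y_0,D_0)=v\,c_I(\P^n)$ for all $I$ \cite{Mum}.
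\item[(c)] Some $\Lambda_0$ has positive first Betti number \cite{Sh,Wa}.
\end{itemize}
By (a), the components of $D_0$ are linearly independent in cohomology, and so $b_1(Y_0)=b_1(U_0)$. Thus the variety $Y_0$ in (c) has a nonzero
holomorphic $1$-form.

The immersion statement in the next lemma, and the use of the commensurator, are due to Eyssidieux \cite{Ey} (see also \cite{LP}). We give the proof
because we need the statement about mirrors as well.

\begin{lem} \label{l81}
Let $M_1,\ldots,M_s\subset\B$ be mirrors. There is a neat normal subgroup $\Lambda_0\subset\Lambda$ of finite index such that the Albanese map
$\alpha$ of $Y_0$ is an immersion on $U_0$, and the image of no $M_i$ is contained in $\alpha(D_0)$.
\end{lem}

\begin{proof}
Let $\HH$ be the space of holomorphic functions $h$ on $\B$ such that $dh$ comes from a holomorphic $1$-form on some $Y_0$. It is invariant under the
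commensurator, and it contains a nonconstant function by (c). Its closure $\bar\HH$, for uniform convergence on compact sets, is invariant under
$\PU(n,1)$. Averaging over rotations, we see that $\bar\HH$ contains the homogeneous components of its elements. By transitivity it contains a nonzero
linear form, and hence all of them. So it contains the coordinate $(2z_1-1)/(2-z_1)$ of an automorphism of $\B$, and therefore all powers of $z_1$. It
follows that $\bar\HH$ contains all powers of linear forms, and so all polynomials.

Thus the differentials of the elements of $\HH$ span every cotangent space of $\B$. For $\Lambda_0$ normal in $\Lambda$, the set of points of $\B$ where
$\alpha$ is not an immersion is the preimage of a Zariski closed subset of $\Lambda\backslash\B$. These subsets decrease with $\Lambda_0$, and their
intersection is empty. So one of them is empty.

The restriction of $\HH$ to each $M_i$ has infinite dimension. Shrinking $\Lambda_0$, we may assume that the $1$-forms of $Y_0$ span a space of
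dimension at least $n$ on each $M_i$. By (a), $\alpha(D_0)$ is a finite union of translates of abelian subvarieties of dimension less than $n$. It
cannot contain the image of $M_i$.
\end{proof}

\begin{thm} \label{t81}
Assume that $\PU(n,1)$ contains an arithmetic lattice $\Lambda$ generated by complex reflections. Let $\Gamma$ be a projective group. Then, there are
nonsingular projective $n$-folds $X_k$, with ample canonical class and $\pi_1(X_k)\simeq\Gamma$, such that for all $I$
$$\lim_{k\to\infty}\frac{c_I(X_k)}{c_1^n(X_k)}=\frac{c_I(\P^n)}{c_1^n(\P^n)}.$$
\end{thm}

\begin{proof}
Let $r_1,\ldots,r_s$ be complex reflections generating $\Lambda$, and let $q$ bound their orders. Apply Lemma \ref{l81} to their mirrors $M_i$, and
choose $p_i\in M_i$ whose image in $J:=\Alb(Y_0)$ is not in $\alpha(D_0)$.

Let $m$ be a positive integer. By residual finiteness, $\Lambda$ has a normal subgroup $\Lambda_m$ of finite index with two properties. It lies in
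the kernel of $\Lambda_0\to H_1(J,\Z/m\Z)$, and the corresponding map of toroidal compactifications $g:F\to Y_0$ has ramification index $e_l\geq m$
over each component $D_{0,l}$ of $D_0$. By the first property, $\alpha\circ g=[m]\circ\varphi$ for some $\varphi:F\to J$.

The group $\bar G:=\Lambda/\Lambda_m$ acts on $F$. Each of its elements induces an affine automorphism of $\Alb(Y_0)$, and this has a unique lift
through $[m]$ which is compatible with $\varphi$. So $\bar G$ acts on the target of $\varphi$, and $\Lambda_0$ acts there by $m$-torsion translations.
Fix a very ample divisor $\Theta$ on $J$. Let $A_J$ be the tensor product of the pull-backs of $\O_J(m\Theta)$ by a set of representatives of
$\Lambda/\Lambda_0$. It is very ample and $\bar G$-invariant, and its numerical class is $m\theta$, with $\theta$ independent of $m$. Define
$A=\varphi^*A_J$, $G$ and $V$ as in Remark \ref{r61}.

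Let $\gamma_i\in\bar G$ and $x_i\in F$ be the images of $r_i$ and $p_i$. The fiber of $\varphi$ through $x_i$ lies in $g^{-1}(U_0)$, where $\varphi$
is an immersion. A lift of $\gamma_i$ has at most $q$ eigenvalues, since one of its first $q$ powers is a scalar. We thus have a marking of type
$(q,s+1)$, independently of $m$. Let $X$ be the variety of Section \ref{s5}.

The group $\Lambda=\Pi(\Lambda_m\backslash\B,\bar G)$ maps onto $\Pi(F,\bar G)$, and $r_i$ goes to the class $[\gamma_i,x_i]$. Hence $\Pi_0=1$, and
Proposition \ref{p63} gives $\pi_1(X)\simeq\Gamma$. The positive dimensional components of the fibers of $\varphi$ lie in the boundary of $F$. There
$K_F$ restricts to the conormal bundle, which is ample. So $K_X$ is ample for $b$ large, by Proposition \ref{p62}. Finally,
$$c(F)=g^*\Big(\bar c(Y_0,D_0)\prod_l\big(1+\tfrac1{e_l}D_{0,l}\big)\Big),\qquad A\equiv\tfrac1m\,g^*\alpha^*\theta.$$
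By Proposition \ref{p61} and (b),
$$\lim_{b\to\infty}\frac{c_I(X)}{d_b}=\frac{v\,c_I(\P^n)}{[\Lambda:\Lambda_0]}+O(1/m).$$
We conclude by letting $m\to\infty$, with $b$ large enough for each $m$.
\end{proof}

\begin{cor} \label{c81}
Let $2\leq n\leq 10$ or $n=13$. Then, there are nonsingular simply connected projective $n$-folds with ample canonical class and
$c_1^n/(c_1^{n-2}c_2)$ arbitrarily close to $2(n+1)/n$.
\end{cor}

\begin{proof}
The value of this ratio for $\P^n$ is $2(n+1)/n$. By Theorem \ref{t81}, we only need arithmetic lattices generated by complex reflections. Allcock
constructed them for $n\leq5$ in \cite{A1}, and for $n=13$ in \cite{A2}. For $5\leq n\leq9$, take the lattice of Mostow and Thurston \cite{Mos,Th}
with weights $\frac16(1,\ldots,1,10-n)$ on $n+3$ points. It is defined over the Eisenstein integers, and it is generated by the half twists of the
points of weight $\frac16$, which act as complex reflections of order $3$. For $n=10$, take the monodromy lattice of cubic threefolds \cite{ACT}. It
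is generated by the meridians of the discriminant, which also act as complex reflections of order $3$.
\end{proof}

\end{document}
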